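\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\title{Irrational Geometric Signatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SL}{\mathrm{SL}}
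\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cusp}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\spe}{\mathrm{sp}}

\begin{document}

\begin{abstract}
For a complete manifold of finite volume which has a covering of bounded geometry, Jeff Cheeger and Mikhael Gromov identified the integral of Hirzebruch's $L$-form with an $L^2$-signature, and they conjectured that this number is rational. Xiaochun Rong proved the conjecture in dimension four. We show that it fails in every sufficiently large dimension divisible by four, where in fact each real number occurs. The examples are built from torus bundles over congruence coverings of the space of lattices of rank four, together with a rounding procedure for real cochains.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
A complete surface of finite area with bounded Gaussian curvature $K$ need not be compact, and yet it obeys the formula of \emph{Gauss and Bonnet} (see \cite{Huber}):
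\[\frac1{2\pi}\int_M K=\chi(M).\]
A priori the improper integral could be any real number. It is an integer because the ends of $M$ are so thin that the boundary terms of a suitable exhaustion disappear in the limit.

For an oriented Riemannian manifold of dimension $4k$ there is a second distinguished curvature integral,
\[\sigma(M)=\int_M L_k\big(p_1(\nabla),\dots,p_k(\nabla)\big),\]
where $L_k$ is Hirzebruch's polynomial and $\nabla$ is the Levi-Civita connection. If $M$ is closed, this is the signature. If $M$ is compact with boundary, its fractional part is a secondary invariant of the boundary, of the kind which led Jeff Cheeger and James Simons to differential cohomology \cite{CS}. If $M$ is complete, with bounded curvature and finite volume, then the integral converges and is called the \emph{geometric signature}. Its fractional part is a limit of secondary invariants of thinner and thinner hypersurfaces. This paper is about the values which such a limit can take.

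\subsection{Characteristic numbers of open manifolds}
In general the geometric signature depends on the metric. Cheeger and Gromov \cite{CG1,CG2} found the hypothesis which makes it a topological invariant. One says that $M$ has \emph{bounded covering geometry} if its curvature is bounded and some regular covering of $M$ has positive injectivity radius. Locally symmetric spaces of finite volume are the basic examples. Among complete metrics of finite volume with bounded covering geometry, $\sigma(M)$ does not depend on the metric, and it equals an $L^2$-signature. As a difference of von Neumann dimensions, it still has no evident arithmetic property. We quote the following conjecture from Rong's survey \cite[Section 1d]{RongICM}.

\begin{conjecture}[Cheeger--Gromov]
The geometric signature of a complete manifold of finite volume with bounded covering geometry is a rational number.
\end{conjecture}

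\subsection{Torus actions and the moment map}
The evidence for the conjecture comes from equivariant geometry. The ends of $M$ are collapsed and therefore carry local torus actions \cite{CG3}. An invariant connection has a moment map, which enters the equivariant characteristic forms of Nicole Berline and Mich\`ele Vergne \cite{BV} and their differential refinements by Andreas K\"ubel and Andreas Thom \cite{KT}. For a free action the moment map is the obstruction to descending the connection to the quotient \cite[Section 5.1]{KT}. Once it has been removed, all characteristic forms of top degree vanish. So one expects an end with locally free actions to contribute only rational numbers, which come from finite isotropy groups.

Xiaochun Rong proved the conjecture in dimension four \cite{Rong4}. He constructs locally free actions near infinity and applies his theorem on limiting $\eta$-invariants of three-manifolds \cite{Rong3}. In higher dimensions, Cheeger and Rong \cite{CR} obtain a pure structure with $\pi_1$-injective orbits on collapsed manifolds with bounded covering geometry, provided that the diameter is bounded and the fundamental group is torsion free. Without such hypotheses the actions may have singular orbits, where the moment map cannot be removed. We will see that the residues at these orbits can add up to any real number.

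\subsection{Irrational signatures}
Our main result disproves the conjecture (see Theorem \ref{thm:main}).

\begin{maintheorem}
There is an integer $k_0$ with the following property. For every $k\geq k_0$ and every $\alpha\in\R$ there exists a connected, complete, oriented Riemannian manifold $M$ of dimension $4k$ such that
\[|\sec_M|\leq 1,\qquad \vol(M)<\infty,\qquad \sigma(M)=\alpha,\]
and such that a regular covering of $M$ has injectivity radius at least $1$. The deck group of this covering is a subgroup of a direct sum of finite groups.
\end{maintheorem}

In particular the deck group is amenable and residually finite. So the conjecture already fails for the profinite coverings considered in \cite{CG1}.

The proof exploits the difference between the mass of a real cycle and the volume of its support. A cycle on which the $L$-class takes the value $1$ has mass bounded from below. It may nevertheless be concentrated, with large multiplicities, on a set of tiny volume. Suppose that such a cycle can be pushed to infinity along a real chain $H$ whose support has finite volume. Rounding the coefficients of $tH$ down to integers gives an integral cycle $\partial\lfloor tH\rfloor$ with \emph{bounded} multiplicities, and the $L$-form integrates to $t$ over it. Section \ref{sec:models} makes this precise, in the dual language of cochains, and turns the integral cycle into a manifold.

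The cycles of small support are constructed in Section \ref{sec:small}, which is the main part of the paper. We start from the tautological torus bundle over the space of unimodular lattices of rank four. Where a lattice has a distinguished shortest vector, we collapse the circle in its direction, and this creates a residue. The homology of $\SL_4(\Z)$ allows us to move the resulting cycle to lattices with \emph{two} independent vectors of length about $\eps$. These lattices have total measure about $\eps^8$. Their tori, rescaled to injectivity radius one, have volume about $\eps^{-4}$. We gain the factor $\eps^4$. A congruence covering, a quotient by finite groups of translations and some explicit bordisms of nilmanifolds then produce cycles to which the rounding procedure applies. Section \ref{sec:homologies} connects these cycles by homologies of polynomial size, and in Section \ref{sec:examples} we pass to a Cartesian power to make the total volume finite.

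Several ideas are borrowed. Small supports with large multiplicities are familiar from systolic freedom with finite coefficients \cite{Freedman}. Unipotent subgroups are used in \cite{ABFG} to find small models for congruence coverings. Rounding of real cochains is a tool of quantitative topology \cite{CDMW}. The perturbation argument in Section \ref{sec:perturb} follows Donaldson \cite{Donaldson}, and Lemma \ref{lem:mitosis} is a variant of the mitoses of Baumslag, Dyer and Heller \cite{BDH}.

\section{Models for cohomology at a fixed scale}\label{sec:models}

\subsection{Bounded covering geometry}
Our objects come in families, usually indexed by a prime $N$. The letters $C,\rho,r$ denote positive constants which do not depend on the member of the family. We increase $C$ and decrease $\rho$ and $r$ finitely many times without comment. A tensor is \emph{bounded} if it and all its covariant derivatives are bounded by constants which depend only on the order of the derivative. A smooth map is \emph{controlled} if its differential is bounded in this sense. Manifolds need not be complete, and $\Sigma^\rho$ is the open $\rho$-neighbourhood of a subset $\Sigma$.

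\begin{defn}
A Riemannian manifold $P$ has \emph{bounded geometry along} $\Sigma\subset P$ if, for some $\rho$, the curvature tensor is bounded on $\Sigma^\rho$ and the exponential map at each point of $\Sigma$ is defined and is an embedding on the ball of radius $\rho$. It has bounded geometry \emph{at scale} $s$ if this holds after all distances are divided by $s$. It has \emph{bounded covering geometry along} $\Sigma$ if a covering of $P$, which is part of the data, has bounded geometry along the preimage of $\Sigma$.
\end{defn}

Coverings may be disconnected. Boundaries always have product collars, and the definition is applied after attaching a cylinder. We will use four standard facts. In the first two, $P$ has bounded covering geometry along $\Sigma$.

\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item\label{G:net} Averaging over small balls in the tangent spaces turns Lipschitz functions near $\Sigma$ into controlled ones. So if $s$ is small and $\{y_a\}$ is a maximal $s$-separated subset of $\Sigma^{\rho/2}$, there are controlled functions $0\leq\chi_a\leq1$ which equal $1$ on $B(y_a,s)$ and are supported in $B(y_a,2s)$. By the Bishop--Gromov inequality each ball $B(y_a,3s)$ meets a bounded number of the others. Hence these balls can be coloured with boundedly many colours, so that balls of the same colour are disjoint. The functions $\varphi_a=\chi_a/\sum_b\chi_b$ form a controlled partition of unity on $\Sigma^{\rho/2}$.

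\item\label{G:stokes} Let $P$ be oriented and $\vol(\Sigma^\rho)<\infty$. If $\beta$ is a bounded form supported in $\Sigma$, then $\int_Pd\beta=0$ (compare \cite{Gaffney}). Indeed $\sum_a d(\varphi_a\beta)$ converges absolutely in $L^1$. Therefore, on a complete manifold of finite volume with bounded covering geometry, a bounded change of a connection with bounded curvature does not change its characteristic numbers.

\item\label{G:conf} Let $u\geq0$ be a controlled function. If $g$ has bounded geometry at scale $e^{-u(y)}$ at each point $y\in\Sigma$, then $e^{2u}g$ has bounded geometry along $\Sigma$. To see this, write $e^{2u}g=e^{2(u-u(y))}\cdot e^{2u(y)}g$.

\item\label{G:glue} Let $P$ be glued along hypersurfaces from a bounded number of possibly disconnected pieces, each with a covering of degree at most $N^C$. Suppose that, over each component of a hypersurface, both coverings are unions of copies of the same connected covering. After passing to disjoint copies we may assume that all degrees agree. The coverings can then be glued to a covering of $P$ of degree at most $N^C$.
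\end{enumerate}

\subsection{Coarse cochains}
We use the Alexander--Spanier model of cohomology \cite[Chapter 6]{Spanier}, but we do not pass to the limit of small scales.

\begin{defn}
An \emph{$r$-cochain} of degree $j$ on $P$ is an arbitrary real function on the tuples $(y_0,\dots,y_j)$ of points with mutual distances less than $r$. Its coboundary is
\[\delta h(y_0,\dots,y_{j+1})=\sum_i(-1)^ih(y_0,\dots,\widehat{y_i},\dots,y_{j+1}).\]
A cochain is \emph{carried by} $\Sigma$ if it vanishes on every tuple with an entry outside $\Sigma$.
\end{defn}

No bound on the values of a cochain is required. What matters is that $r$ is uniform. Cochains can be restricted to smaller scales and pulled back along Lipschitz maps. In particular an $r$-cochain remains one if the metric is enlarged. The Alexander--Whitney formula defines a cross product which satisfies the Leibniz rule. These operations enlarge carriers by at most $Cr$, which we will ignore.

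Let $P$ be oriented. An $r$-cocycle $x$ of degree $j$ with compact carrier has a class $[x]\in H^j_c(P;\R)\cong H_{\dim P-j}(P;\R)$. For a characteristic class $p$ we write
\[p(x)=\langle p(TP)\cup[x],[P]\rangle.\]

\begin{example}
On a circle of length less than $r$, every $r$-cocycle of positive degree is a coboundary. Coarse cocycles do not see collapsed directions.
\end{example}

\begin{example}\label{ex:integration}
Let $\beta$ be a closed form, and suppose that $P$ itself has bounded geometry along its support. Integration over geodesic simplices, defined as iterated geodesic cones, gives an $r$-cocycle $I(\beta)$. The geodesic homotopy from a small smooth simplex to the geodesic one shows that $I(\beta)$ represents the class of $\beta$. Both the cocycle and the homotopy commute with the projection of a Riemannian product to one of its factors.
\end{example}

Without collapse, coboundaries can be found at a fixed scale as well.

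\begin{lemma}\label{lem:thick}
Let $P$ have bounded geometry along a relatively compact open set $U$. Let $x$ be an $r$-cocycle carried by a compact subset of $U$, with $[x]=0$ in $H^j_c(U;\R)$. Then $x=\delta h$ for an $r'$-cochain $h$ carried by $U^{\rho/2}$. Here $r'$ depends only on $r$, $\rho$ and the curvature bound.
\end{lemma}
\begin{proof}
Take $s$ much smaller than $r$ and $\rho$, and a finite $s/2$-dense subset $\{y_a\}$ of $U^{\rho/2}$. The balls $B(y_a,s)$ are convex. Let $\Omega$ be their union and $\mathcal N$ their nerve, and let $\Omega_0$ and $\mathcal N_0$ be formed from the balls which miss $U$. Evaluation at the centres turns $x$ into an ordered cocycle of $(\mathcal N,\mathcal N_0)$. It represents the image of $[x]$ in $H^j(\Omega,\Omega_0)=H^j(\mathcal N,\mathcal N_0)$, so it equals $\delta h_0$ for a relative cochain $h_0$.

Let $n$ send a point of $U^{\rho/2}$ to a nearest centre. It maps tuples of diameter less than $s/2$ to simplices, and on such tuples $n^*x=\delta n^*h_0$. The prism formula gives $x-n^*x=\delta h_1$ with
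\[h_1(y_0,\dots,y_{j-1})=\sum_i(-1)^ix(ny_0,\dots,ny_i,y_i,\dots,y_{j-1}).\]
The cochain $h=n^*h_0+h_1$ is carried by $U^{3s}$ and extends by zero.
\end{proof}

\subsection{Donaldson's perturbation}\label{sec:perturb}
Write $S^j=\R^j\cup\{\infty\}$. A map $F\colon P\to S^j$ is \emph{$\eta$-transverse} if $dF$ has a right inverse of norm at most $1/\eta$ at all points where $|F|\leq\eta$.

\begin{lemma}\label{lem:transverse}
Let $P$ have bounded covering geometry along $\Sigma$, and let $F\colon P\to S^j$ be controlled with $\{|F|\leq1\}\subset\Sigma$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item A controlled homotopy, supported in $\{|F|<1\}$, makes $F$ $\eta$-transverse for a uniform $\eta>0$.
\item If $F$ is $\eta$-transverse, then $M=F^{-1}(0)$ is complete and has bounded covering geometry for the induced covering. For a disc $D\subset\R^j$ of uniform radius there is a diffeomorphism $F^{-1}(D)\cong M\times D$ over $D$ which is controlled in both directions. In particular $\vol(M)\leq C\vol(\Sigma)$.
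\end{enumerate}
\end{lemma}
\begin{proof}
Choose $s$ in \ref{G:net} so small that the balls $B(y_a,2s)$ which meet $\{|F|\leq1/2\}$ lie in $\{|F|<3/4\}$, and discard all other balls. The maps $F\circ\exp_{y_a}$ on the closed Euclidean $s$-ball form a precompact family in $C^\infty$. By Sard's theorem and compactness, for every $\eta_1>0$ there is an $\eta_2>0$ such that each of them becomes $\eta_2$-transverse after subtraction of a constant $w_a$ with $|w_a|<\eta_1$. Subtract $\sum\chi_aw_a$ from $F$, where the sum runs over the balls of the first colour. Repeat this for each of the other colours, with perturbations so small that they preserve half of the transversality already achieved. We keep the total perturbation below $1/4$, so that no small values appear outside the original set $\{|F|\leq 1/2\}$. This proves (i).

By the implicit function theorem, the preimage of $M$ in the covering is a graph with uniform bounds in each ball of a uniform radius centred on it. So it is complete and has bounded geometry. The diffeomorphism is obtained by lifting the radii of $D$ orthogonally to the fibres of $F$.
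\end{proof}

\subsection{A rounding argument}
\begin{theorem}\label{thm:round}
Let $P$ be an oriented Riemannian manifold and $G$ a discrete group. Suppose that a principal $G$-bundle gives $P$ bounded covering geometry along a closed connected set $\Sigma$ with $\vol(\Sigma^\rho)<\infty$. Let $h$ be an $r$-cochain carried by $\Sigma$, such that $x=\delta h$ has a compact carrier and $L(x)\neq0$.

Then for $4k\geq\dim P+4$ and every $\alpha\in\R$ there is a connected, complete, oriented manifold $M^{4k}$ of finite volume with $\sigma(M)=\alpha$, which has bounded covering geometry for a principal $G$-bundle.
\end{theorem}
\begin{proof}
We may multiply $P$ by $\R$ and $h$ by the cocycle $\delta1_{(0,\infty)}$. After doing so at most twice, the degree $j$ of $x$ is odd and at least $3$.

\emph{Step 1: A bounded integral cocycle.} Take $s$ in \ref{G:net} much smaller than $r$ and $\rho$. Let $\mathcal N$ be the nerve of the balls $B(y_a,3s)$, with its vertices ordered. It has finite dimension. Evaluation at the centres turns $h$ and $x$ into simplicial cochains, and $x$ is non-zero on only finitely many simplices. Choose $t_0>0$ with $t_0|x|\leq1$ on all of them. For $|t|\leq t_0$ put
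\[z=\delta\lfloor th\rfloor=tx-\delta\{th\},\]
where $\lfloor\cdot\rfloor$ and $\{\cdot\}$ are the integral and the fractional part. This is an integral cocycle with $|z|\leq j+2$. It vanishes on simplices without a vertex in $\Sigma$.

For a simplicial cochain $w$, let $W(w)$ be the pullback of its Whitney form along $\varphi=(\varphi_a)\colon\Sigma^{\rho/2}\to|\mathcal N|$. The map $W$ commutes with the differentials, and it sends cochains with bounded values to bounded forms. The form $W(x)$ represents $[x]$. The forms $W(z)$ and $W(\{th\})$ are supported in $\Sigma^{10s}$ and extend by zero. Hence \ref{G:stokes} gives
\begin{equation}\label{eq:linear}
\int_PL(\nabla)\wedge W(z)=t\,L(x).
\end{equation}

\emph{Step 2: A submanifold.} The $l$-simplices of the simplicial set $K(\Z,j)$ are the normalized integral $j$-cocycles on $\Delta^l$. Let $\mathcal K$ be the finite simplicial subset generated by those with $l\leq\dim\mathcal N$ and with absolute value at most $j+2$. Then $z$ is a simplicial map $\mathcal N\to\mathcal K$ which pulls the tautological cocycle $\iota$ back to $z$. Since $j$ is odd, a theorem of Serre \cite[Chapter V]{Serre} gives a based map $q\colon|\mathcal K|\to(S^j,\infty)$ which pulls the generator back to $b[\iota]$, for some integer $b\neq0$. We choose $q$ smooth on each simplex. Neither $q$ nor $b$ depends on $t$.

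The composition $F=q\circ z\circ\varphi$ is controlled, because $\mathcal K$ is finite. It equals $\infty$ outside $\Sigma^{10s}$, so it extends to $P$. Let $F'$ be a perturbation as in Lemma \ref{lem:transverse}, with zero set $M_t$ and tube $M_t\times D$. Choose a $j$-form $\omega$ of integral one supported in $D$. By the simplicial de Rham theorem \cite[Chapter 2]{Dupont}, $q^*\omega$ and $b$ times the Whitney form of $\iota$ differ by the differential of a simplicial form on $\mathcal K$. This form has positive degree, so it vanishes on the degeneracies of the base point. Pulling it back, and using the controlled homotopy from $F$ to $F'$, we see that $F'^*\omega-bW(z)$ is the differential of a bounded form supported in $\Sigma^{10s}$.

On each slice $M_t\times\{w\}$, the bundle $TP$ is $TM_t\oplus\R^j$ with a connection at bounded distance from the Levi-Civita connection of $M_t$. Now \ref{G:stokes}, Fubini's theorem and \eqref{eq:linear} show that
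\[\sigma(M_t)=\int_PL(\nabla)\wedge F'^*\omega=b\,t\,L(x).\]

\emph{Step 3: Connectedness.} The manifold $M_t$ may have infinitely many components. Choose a controlled function $\psi\colon P\to[-2,2]$ which is $2$ on $\Sigma^{\rho/4}$ and $-2$ outside $\Sigma^{\rho/3}$. By Lemma \ref{lem:transverse} we may assume that it is $\eta$-transverse. Put $l=4k-\dim P\geq2$. The function $|v|^2-\psi(y)$ on $P\times\R^{l+1}$ is then uniformly transverse as well. Let $\widehat P$ be the component of its zero set which contains the connected set $\Sigma^{\rho/4}\times S^l(\sqrt2)$. It is complete, has finite volume and has bounded covering geometry. A reflection of $\R^{l+1}$ reverses its orientation, so $\sigma(\widehat P)=0$.

Choose an integer $n\geq1$ and $|t|\leq t_0$ with $nbt\,L(x)=\alpha$. Disjoint discs in $S^l$ provide $n$ disjoint tubes $M_t\times D^{j+l}$ in $\widehat P$. A bounded change of the metric makes slightly smaller tubes into Riemannian products, and by \ref{G:stokes} it preserves $\sigma(\widehat P)$. Since $L(x)\neq0$, the dimension of $M_t$ is divisible by four, and hence $j+l=4d$ for an integer $d$. Replace each tube by $M_t\times(D^{4d}\mathbin{\#}\CP^{2d})$ with a product metric. Each replacement adds $\sigma(M_t)\sigma(\CP^{2d})=\sigma(M_t)$ to the geometric signature. The result $M$ is connected, because $M_t$ has codimension at least two. The collapse of the summands $\CP^{2d}$ maps it to $P$, and the pullback of the $G$-bundle has bounded geometry.
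\end{proof}

\section{The construction of small cycles}\label{sec:small}

\subsection{The space of lattices}
Let $\Gamma=\SL_4(\Z)$. Let $\widetilde\X$ be the manifold of linear maps $b\colon\R^4\to\R^{10}$ with $\det(b^Tb)=1$. The connected group $\mathrm{SO}(10)\times\SL_4(\R)$ acts transitively on it with compact stabilizers, and we fix an invariant metric. The quotient
\[\X=\widetilde\X/\Gamma\]
is a complete oriented manifold of dimension $39$ and finite volume. Its points are the oriented lattices $b\Z^4\subset\R^{10}$ of covolume one. The first two successive minima $\lambda_1\leq\lambda_2$ of the lattice are functions on $\X$ with Lipschitz logarithms. On the open set
\[\Cusp=\{\lambda_2>2\lambda_1\}\]
the shortest vector is unique up to sign.

The mean value formula of Siegel and Rogers \cite{Rogers} says that the average number of linearly independent pairs of lattice vectors of length at most $R$ is the square of the volume of the $R$-ball in $\R^4$. Hence
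\begin{equation}\label{eq:siegel}
\vol\{\lambda_2\leq R\}\leq CR^8.
\end{equation}

We also need the cohomology of $\Gamma$.

\begin{theorem}[Lee--Szczarba \cite{LS}, see also {\cite[Table 1]{CFP}}]\label{thm:LS}
The group $H^i(\SL_4(\Z);\Q)$ is $\Q$ for $i=0,3$ and vanishes for all other $i$.
\end{theorem}

Consider the abelian groups of unipotent matrices
\[U=\Big\{1+\sum_{i=2}^4\theta_iE_{1i}\Big\},\qquad U'=\Big\{1+\sum_{i=1}^3\theta'_iE_{i4}\Big\}.\]
For $0<\tau\leq1/3$ let $b_\tau$ be $\diag(\tau,\tau^{-1/3},\tau^{-1/3},\tau^{-1/3})$ followed by the inclusion $\R^4\subset\R^{10}$. The orbits $b_\tau U$ and $b_\tau U'$ project to embedded three-dimensional tori $S_\tau$ and $S'_\tau$ in $\X$. Their normal bundles are trivialized by the group actions. On both tori the shortest vector is $be_1$, and $\lambda_1=\tau$ and $\lambda_2\geq\tau^{-1/3}>4\lambda_1$. Their homology classes in $\Cusp$ do not depend on $\tau$ and are denoted by $[S]$ and $[S']$.

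\begin{lemma}\label{lem:tori}
The tori can be oriented so that the following holds. For some integer $a\geq1$ one has $a[S]=a[S']$ in $H_3(\Gamma;\Z)$. For every $\eps\leq1/3$, the tori $S_\eps$ and $S'_\eps$ are rationally homologous inside the shell $\{\eps/2<\lambda_1<2\eps\}$.
\end{lemma}
\begin{proof}
The involution $\gamma\mapsto(\gamma^T)^{-1}$ acts by a sign on $H_3(\Gamma;\Q)=\Q$. It carries $U\cap\Gamma$ to a conjugate of $U'\cap\Gamma$. So the two classes agree rationally up to sign, which gives the first assertion.

Let $\mathcal Z$ be the quotient by $\Gamma$ of the contractible space of positive definite matrices of determinant one. It is an oriented rational homology manifold of dimension $9$, with the rational homology of $\Gamma$. The fibres of $b\mapsto b^Tb$ are $5$-connected Stiefel manifolds. Thus, over every open subset of $\mathcal Z$, the map $\X\to\mathcal Z$ is an isomorphism on $H_3(\,\cdot\,;\Q)$, and we may argue in $\mathcal Z$.

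The well-rounded retraction \cite{Ash} shrinks the orthogonal complement of the span of the shortest vectors until these vectors span everything. When the covolume is normalized, $\lambda_1$ does not decrease during this deformation, and $\lambda_1\geq1$ at its end. So the open set $O=\{\lambda_1>\eps/2\}$ and the compact set $K=\{\lambda_1\geq2\eps\}$ are both homotopy equivalent to $\mathcal Z$. Poincar\'e duality and Theorem \ref{thm:LS} give
\[H_4(O,O\setminus K;\Q)\cong\check H^5(K;\Q)=H^5(\Gamma;\Q)=0.\]
Therefore $H_3(O\setminus K;\Q)$ injects into $H_3(O;\Q)=H_3(\Gamma;\Q)$.
\end{proof}

Let $\T=\widetilde\X\times_\Gamma T^4\to\X$ be the flat torus bundle with fibres $b\R^4/b\Z^4$. Over $\Cusp$ the shortest vector spans a circle subgroup $T_1$ of each fibre. Let $e$ be the Euler class of the circle bundle $\T\to\T/T_1$. It is twisted by the sign of the shortest vector, and so is the orientation of the fibres of $\T/T_1\to\Cusp$. Integration of $e^3$ over these fibres therefore defines a class $\kappa\in H^3(\Cusp;\R)$. In the coordinates $y_i$ of $T^4$, the class $e$ is $\pm\sum_{i=2}^4d\theta_i\wedge dy_i$ over $S_\tau$ and $\pm d\theta_1'\wedge dy_4$ over $S'_\tau$. Hence
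\begin{equation}\label{eq:kappa}
\langle\kappa,[S]\rangle=\pm6,\qquad\langle\kappa,[S']\rangle=0.
\end{equation}

\begin{remark}
By \eqref{eq:kappa} the homology of Lemma \ref{lem:tori} has to leave $\Cusp$. Its part outside $\Cusp$ lies in the small set of \eqref{eq:siegel}. For lattices of rank two there is no such phenomenon, since a unimodular lattice in the plane cannot have two independent short vectors.
\end{remark}

\subsection{Fillings of nilmanifolds}\label{sec:fill}
For $n\geq1$ let $H_n$ be the seven-dimensional nilmanifold whose fundamental group has a central generator $\zeta$ and generators $\theta_i,\xi_i$ for $i=2,3,4$, with
\[[\theta_2,\xi_2]=[\theta_3,\xi_3]=\zeta,\qquad[\theta_4,\xi_4]=\zeta^n.\]
Let $J$ be the nilmanifold with central generators $\zeta_1,\zeta_2,\zeta_3$ and further generators $\theta_1',\theta_2',\theta_3',\xi_4$, with $[\theta'_i,\xi_4]=\zeta_i$. All other pairs of generators commute. The circle in the direction of $\zeta$, respectively $\zeta_1$, is called the \emph{central circle}. We have
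\[\T|_{S_\tau}=H_1,\qquad\T|_{S'_\tau}=J,\]
where $\zeta=e_1$, $\zeta_i=e_i$ and $\xi_i=e_i$. We use left-invariant metrics for which the logarithms of the generators are orthogonal. The volume of such a metric is the product of their lengths. In the \emph{standard metric} all lengths are one.

Let $N$ be an odd prime and let $A_0\subset T^4$ be generated by $e_1/N,e_2/N,e_3/N$. This subgroup is invariant under the monodromy of both bundles, so we can divide each fibre by it. We obtain $J/A_0$ and $H_1/A_0=H_N$, where now $\zeta=e_1/N$, $\xi_2=e_2/N$, $\xi_3=e_3/N$ and $\xi_4=e_4$. The aim of this subsection is to fill these quotients by manifolds of small volume.

A \emph{marking} of $H_N$ or $J$ assigns to each generator $g$ a number $\ord(g)$. It equals $N$, except that $\theta_4$ and $\xi_4$ in $H_N$ may have $\ord=1$. The elements $g^{\ord(g)}$ generate a normal subgroup, and so a marking defines a finite regular covering. A metric with lengths $\ell_g$ is \emph{admissible} for the marking if the central generators have length $1/N$ and the others satisfy
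\[1/\ord(g)\leq\ell_g\leq N,\qquad \ell_g\ell_{g'}\geq n/N\]
whenever $[g,g']$ is the $n$-th power of a central generator.

\begin{lemma}\label{lem:collar}
Two metrics which are admissible for the same marking can be joined by a metric on a cylinder whose marked covering has bounded geometry. The volume of the cylinder is at most $C\log N$ times the larger of the two volumes.
\end{lemma}
\begin{proof}
Interpolate the numbers $\log\ell_g$ along a line segment, using an interval of length $C\log N$ and a controlled parametrization which is constant near the ends. Admissibility is preserved, and the logarithm of the volume is interpolated in the same way. The second inequality bounds the structure constants of the orthonormal frame, so the curvature is bounded. A non-trivial element of the marked subgroup either has an image of length at least one in the abelianized Lie group, or it is central with a logarithm of length at least one. As the structure constants are bounded, it moves every point by at least $1/C$.
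\end{proof}

The following notion keeps track of characteristic forms.

\begin{defn}[compare {\cite[Sections 4.1 and 5.1]{KT}}]
A linear connection $\nabla$ on a tangent bundle \emph{descends along} a vector field $X$ if it is invariant under the flow of $X$ and its moment map $\nabla_X-L_X$ vanishes.
\end{defn}

In this case $\iota_XR^\nabla=0$, so $\iota_X$ annihilates all characteristic forms. The property is preserved when connections are glued by an $X$-invariant partition of unity. On a principal or flat torus bundle, the tangent bundle is the pullback of the bundle of translation-invariant vector fields on the base. Any connection pulled back from there descends along all translations of the fibres.

\begin{prop}\label{prop:fill}
Let $a$ be as in Lemma \ref{lem:tori}. There are compact oriented Riemannian $8$-manifolds $W$ and $W'$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
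\item The boundary of $W$ consists of $a$ equally oriented copies of $H_1/A_0$, and $\partial W'=J/A_0$. The boundaries carry the quotients of the standard metrics.
\item The volumes of $W$ and $W'$ are at most $CN^{-1}\log N$.
\item Both manifolds have coverings of degree at most $N^C$ with bounded geometry. Over $J/A_0$ the covering consists of copies of $J$. Over $H_1/A_0=H_N$ it consists of copies of the marked covering with $\ord(\theta_4)=\ord(\xi_4)=1$.
\item The tangent bundles carry connections which descend, near each point, along a non-zero vector field. Near the boundary this field generates the central circle.
\end{enumerate}
\end{prop}
\begin{proof}
The manifold $J$ is a principal $T^3$-bundle over $T^4$ with Chern classes $\pm d\theta'_i\wedge dy_4$. All products of two of these vanish, as does the signature of $T^4$. So its class in the oriented bordism group $\Omega_4(BT^3)=\Z\oplus H_4(BT^3;\Z)$ is zero, and $J$ bounds a principal $T^3$-bundle. Extend the standard metric to an invariant metric on this bundle, and let $W'$ be its quotient by $A_0\subset T^3$. The volume of $W'$ is $CN^{-3}$.

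We build $W$ in four steps. The first two are carried out for each of the $a$ boundary components.

\emph{Step 1: Changing the marking.} The given metric on $H_N$ has $\ell_{\xi_2}=\ell_{\xi_3}=1/N$, and the other non-central lengths are one. It is admissible. By Lemma \ref{lem:collar} we pass to the metric in which all non-central lengths are one, which has volume $1/N$.

Let $Y$ be a solid torus with an open ball removed, with meridian $\theta_4$ and longitude $\xi_4$. Let $R\to Y$ be the circle bundle of degree one on both boundary components. It restricts to the Hopf bundle on the sphere. Hence its fibre, and with it every lift of $\theta_4$, is null-homotopic in $R$. Let $E\to T^4\times Y$ be the tensor product of $R^{\otimes N}$ with the circle bundle over $T^4$ whose fundamental group is $\langle\zeta,\theta_2,\xi_2,\theta_3,\xi_3\rangle$. Then $\partial E=H_N\sqcup E_0$, where $E_0$ lies over $T^4\times S^2$. By the homotopy sequence, $\pi_1(E)$ is the quotient of $\pi_1(H_N)$ by the relations $\theta_4=\zeta^N=1$.

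Fix a metric on the base and connections on the two circle bundles, independently of $N$ and standard on the boundary torus. Give the fibres of $E$ the length $1/N$. This extends the metric on $H_N$, and $\vol(E)=C/N$. The curvature form of $E$, multiplied by the length of the fibre, is bounded.

Both markings with $\ord(\theta_4)=1$ extend to coverings of $E$. These are circle bundles with fibres of length one over coverings of $T^4\times Y$, so they have bounded geometry. Their components over $E_0$ agree, since $\pi_1(E_0)$ is generated by $\zeta,\theta_2,\xi_2,\theta_3,\xi_3$. Thus the double $E\cup_{E_0}E$ leads from $H_N$ with $\ord(\xi_4)=1$ to $H_N$ with $\ord(\xi_4)=N$.

\emph{Step 2: Splitting into $N$ copies.} Consider a flat $T^n$-bundle with monodromy in $\SL_n(\Z)$. Give it a metric which is the orthogonal sum of a metric on the base and flat metrics on the fibres. We call it \emph{shrunk} after the fibres have been scaled by $1/N$. A shrunk bundle is equipped with the covering defined by the natural homomorphism from its fundamental group to $(\Z/N)^n\rtimes\SL_n(\Z/N)$. This covering is also a Riemannian covering of the bundle before shrinking. So it has bounded geometry if that bundle has.

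By Lemma \ref{lem:collar} we pass to the metric on $H_N$ with
\[\ell_{\xi_2}=\ell_{\xi_3}=\ell_{\xi_4}=1/N,\qquad\ell_{\theta_2}=\ell_{\theta_3}=1,\qquad\ell_{\theta_4}=N.\]
With its present marking, this is the shrunk pullback of the standard $T^4$-bundle $H_1\to T^2\times S^1$ along the $N$-fold covering of the last circle.

Take a pair of pants with a map to $S^1$ which is an isometry on two boundary circles and constant on the third. Pass to the $N$-fold cyclic covering in which the first and third circles have connected preimages and the second has $N$ preimages. Fill the preimage of the third circle by a disc of bounded geometry and area at most $CN$, for instance by a smoothed hyperbolic disc. We obtain a surface of bounded geometry and area at most $CN$, with a controlled map to $S^1$. Pull $H_1$ back to the product of this surface with $T^2$, and shrink. This is a bordism of volume at most $CN^{-3}$ from $H_N$ to $N$ shrunk copies of $H_1$.

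\emph{Step 3: From $H_1$ to $J$.} We have $\Omega_3(B\Gamma)=H_3(\Gamma;\Z)$. By Lemma \ref{lem:tori} there is a flat $T^4$-bundle over a compact oriented $4$-manifold which is a bordism from $a$ copies of $H_1$ to $a$ copies of $J$. Fix a metric on it which extends the standard ones. We attach $N$ shrunk copies of this bordism to the $aN$ copies of $H_1$ produced so far. This adds a volume of $CN^{-3}$.

\emph{Step 4: Filling $J$.} We are left with $aN$ marked copies of $J$ with $\ell_{\theta'_i}=1$ and $\ell_{\xi_4}=1/N$. By Lemma \ref{lem:collar} we pass to $\ell_{\theta'_i}=1/N$ and $\ell_{\xi_4}=1$, at a cost of $CN^{-4}\log N$ for each copy. Now $J$ is a shrunk flat $T^6$-bundle over the circle $\xi_4$, whose fibre is generated by the $\theta'_i$ and $\zeta_i$. The marked covering is the one attached to this shrunk bundle. Since $\SL_6(\Z)$ is perfect, the bundle extends over a fixed compact oriented surface with one boundary circle. We fill each copy of $J$ by the shrunk extension.

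This completes $W$, and the volumes add up to at most $CN^{-1}\log N$. The coverings fit together by \ref{G:glue}. Apart from the cylinders, all pieces are principal or flat torus bundles, and along their boundaries the fibres contain the central circle. We take pulled back connections on these pieces and interpolate them along the cylinders. This gives (iv).
\end{proof}

\subsection{A version with level structure}
We first fix metrics which do not depend on $N$. Choose a function $\lambda$ on $\X$, with controlled logarithm, such that $\lambda/\lambda_1$ is bounded from above and below. Give $\T$ the metric for which the flat connection is orthogonal to the fibres, the projection is a Riemannian submersion, and the fibres have the metric $\lambda^{-2}|b\,dy|^2$. The fibres have injectivity radius at least $1/C$ and volume at most $C\lambda_1^{-4}$.

On $\T|_\Cusp\times[0,\infty)$ we collapse the cosets of $T_1$ at $t=0$ to points. The result is a plane bundle over $\T|_\Cusp/T_1$, which we call the \emph{cap}. Its metric is the product metric for $t\geq1$. For $t\leq1$ we interpolate the length of the circles so that it becomes $2\pi t$ for $t\leq1/2$. Translations of the fibres remain isometries. The pullback of $\T$ to $\widetilde\X$ has bounded geometry, because $\widetilde\X$ is homogeneous and $\log\lambda$ is controlled. The same holds for the cap over $\{\lambda_2\geq3\lambda_1\}$, since the fibres of $\T/T_1$ also have injectivity radius at least $1/C$.

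Fix $1/3=\tau_0>\tau_1>\dots>\tau_a>0$ and disjoint tubular neighbourhoods $T^3\times D$ of the tori $S'_{\tau_0},S_{\tau_1},\dots,S_{\tau_a}$, where $D$ is an open disc in $\R^{36}$. We change the metrics on a compact set so that these tubes are Riemannian products, and so that $\T$ over them is $J\times D$ or $H_1\times D$ with the standard metric. This only affects the constants.

Now let $N$ be a large prime. Let $\X_N\to\X$ be the covering whose points are lattices together with a subgroup $A$ of order $N^3$ in the $N$-torsion of the fibre of $\T$. Such a subgroup is
\[A_f=\{y/N : y\in\Z^4,\ f(y)\equiv0\bmod N\}\]
for a non-zero linear form $f$ modulo $N$, which is unique up to a scalar. Over $\Cusp$ the covering splits into two parts. The \emph{generic} part $\Cusp^\gen$, where $A\cap T_1=0$, has $N^3$ sheets. The \emph{special} part has $N^2+N+1$ sheets. The subgroup $A_0$ defines \emph{standard lifts} of the tori $S_\tau$, $S'_\tau$ and of their tubes. They are special.

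Let $\eps>0$ be small. It will be a small negative power of $N$.

\begin{lemma}\label{lem:chain}
There is a real $4$-chain $c_N$ in $\X_N$, lying over $\{\lambda_1>\eps/2\}$, with
\[\partial c_N=s_N+\mu\,(S_{\tau_1}+\dots+S_{\tau_a})+\mu'S'_{\tau_0}.\]
Here $\mu,\mu'\in\R$, the tori are the standard lifts, and the following holds.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The cycle $s_N$ lies in $\Cusp^\gen$ over $\{\lambda_2>4\lambda_1\}$, and $\langle\kappa,s_N\rangle=\pm6N^3$.
\item The chain $c_N$ is the sum of a chain over $\{\lambda_2<16\eps\}$ and a chain $c_N^\spe$ whose support has a $\rho$-neighbourhood of volume at most $CN^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Subdivide the homology of Lemma \ref{lem:tori} and write it as $c'+c''$, with $c'$ in $\{\lambda_2<8\lambda_1\}$ and $c''$ in $\{\lambda_2>4\lambda_1\}$. Add to $c''$ the cylinders swept out by $S_\tau$ and $S'_\tau$ for $\eps\leq\tau\leq\tau_0$. Then $\partial(c'+c'')=S_{\tau_0}-S'_{\tau_0}$. In particular the cycle $\partial c'$ lies in $\{\lambda_2>4\lambda_1\}$, where it represents $[S]-[S']$.

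Write $\tr$, $\tr^\gen$ and $\tr^\spe$ for the sums over all lifts, the generic lifts and the special lifts. Then
\[\partial(\tr c'+\tr^\spe c'')=\tr^\gen\partial c'+\tr^\spe S_{\tau_0}-\tr^\spe S'_{\tau_0}.\]
The chain $\tr c'$ lies over $\{\lambda_2<16\eps\}$. The $\rho$-neighbourhood of $\tr^\spe c''$ lies in the special part, which has volume at most $CN^2$. It remains to move the last two terms.

The special subgroups over $b_{\tau_0}$ are the $A_f$ with $f(e_1)=0$, and each is fixed by $U\cap\Gamma$. So $\tr^\spe S_{\tau_0}$ is a sum of $N^2+N+1$ tori of degree one. The lower right block $\SL_3(\Z)$ permutes these subgroups transitively. Join the identity to each of finitely many generators by a path $g_t$ in $\SL_3(\R)$. This group normalizes $U$ and preserves its orientation. Hence the tori $b_{\tau_0}g_tU$ form a homotopy from $S_{\tau_0}$ to itself. The lifts of these homotopies connect every special lift to the standard one. The standard lift is in turn homologous to $\frac1a(S_{\tau_1}+\dots+S_{\tau_a})$ by varying $\tau$.

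The restriction of $f$ to $\langle e_1,e_2,e_3\rangle$ is invariant under $U'\cap\Gamma$. It vanishes only on the standard lift of $S'_{\tau_0}$. On every other component of $\tr^\spe S'_{\tau_0}$, a cyclic permutation of $e_1,e_2,e_3$ turns it into a form with $f(e_1)\neq0$. A path to this permutation in the upper left block $\SL_3(\R)$, which normalizes $U'$, moves the component to a generic lift of $S'_{\tau_0}$. We let $s_N$ be $\tr^\gen\partial c'$ minus the sum of these generic lifts. Then (i) follows from \eqref{eq:kappa}.

The chains added in the last two paragraphs are supported on at most $CN^2$ lifts of finitely many fixed simplices. This proves (ii).
\end{proof}

The manifold $\X$ is collapsed along the shell. Its covering $\X_N$ is not, apart from a small exceptional set on which we enlarge the metric.

\begin{lemma}\label{lem:rescale}
Let $N\geq C\eps^{-4}$ and $u_0=4\log(1/\eps)$. There is a controlled function $u\colon\X_N\to[0,u_0]$ with the following properties. It equals $u_0$ on the $1$-neighbourhoods of the standard tubes and of the support of $c_N^\spe$. The set $\{u>0\}$ has volume at most $\eps^{-C}N^2$. Over $\{\lambda_1\geq\eps/3\}$ the injectivity radius of $\X_N$ is at least $e^{-u}/C$.
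\end{lemma}
\begin{proof}
Choose $\rho$ less than the injectivity radius of $\widetilde\X$, and so small that $-1\in\Gamma$ moves every point by more than $4\rho$. A point of $\X$ with $\lambda_1\geq\eps/4$ has a Minkowski reduced representative $b$, which satisfies
\[C^{-1}\eps|y|\leq|by|\leq C\eps^{-3}|y|\qquad(y\in\R^4).\]
Suppose that $\gamma\in\Gamma\setminus\{1\}$ moves $b$ by a distance $d\leq4\rho$. By homogeneity $|b(\gamma-1)y|\leq Cd\,|by|$ for all $y$. Since $\gamma-1$ is a non-zero integral matrix, it follows that $d\geq\eps^4/C$. It also follows that the entries of $\gamma$ are at most $C\eps^{-4}$ in absolute value, so there are at most $C\eps^{-64}$ such elements. None of them is a scalar matrix. By the assumption on $N$, none is scalar modulo $N$ either. Each of them therefore fixes at most $N^2+N+2$ of the subgroups $A$.

Consider the points of $\X_N$ over $\{\lambda_1\geq\eps/3\}$ with injectivity radius less than $\rho$. For small $\rho$, we have just seen that their $\rho$-neighbourhood meets each fibre of $\X_N\to\X$ in at most $C\eps^{-64}N^2$ points. Let $\mathcal B$ be the union of these points, the standard tubes and the support of $c_N^\spe$. Then $\vol(\mathcal B^\rho)\leq\eps^{-C}N^2$. By the Bishop--Gromov inequality on the complete manifold $\X_N$,
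\[\vol(\mathcal B^{u_0+4})\leq e^{Cu_0}\vol(\mathcal B^\rho)\leq\eps^{-C}N^2.\]
Smoothing a truncated distance function gives a controlled $u$ which is $u_0$ on $\mathcal B^1$ and vanishes outside $\mathcal B^{u_0+4}$. The injectivity radius is at least $\eps^4/C=e^{-u_0}/C$ on $\mathcal B$, and at least $\rho$ at the other points in question.
\end{proof}

We can now assemble the manifold which carries our cycle. Pull $\T$ back to $\X_N$ and divide each fibre by its subgroup $A$. Call the result $\T/A$. Over $\Cusp^\gen$ the group $A$ also acts freely on the cap, because it meets $T_1$ trivially.

\begin{defn}
The oriented $44$-manifold $P_N$ is the union of
\begin{itemize}[leftmargin=*]
\item the product $(\T/A)\times(1,4)$,
\item the part $0\leq t<4$ of the cap over $\Cusp^\gen$, divided by $A$,
\item the \emph{handles} $W\times D$ and $W'\times D$, attached at $t=4$ over the standard tubes.
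\end{itemize}
Its metric is $e^{2u}$ times the metric given by the pieces, where $u=u_0$ on the handles.
\end{defn}

The first two pieces have a regular covering with group $(\Z/N)^3\rtimes\mathrm{GL}_3(\Z/N)$. It is obtained by trivializing the local system $A$ over the base and not dividing by $A$. The elements $\theta_4$ and $\theta'_i$ act trivially on $A_0$, while $\theta_2$ and $\theta_3$ act faithfully through $(\Z/N)^2$. So along the handles this covering consists of the coverings in Proposition \ref{prop:fill}(iii). By \ref{G:glue} we obtain a covering of $P_N$ of degree at most $N^C$.

Place $c_N$ at height $t=2$ in $\X_N\times[1,3]$. Extend $s_N$ downwards and the standard tori upwards by cylinders. This gives a cycle relative to the boundary. By Poincar\'e duality in a thin neighbourhood of this cycle and of the tubes, it is dual to a closed $36$-form $\beta$ supported in that neighbourhood. We choose $\beta$ to be pulled back from $\X_N$ near both ends, and extend it to $\X_N\times\R$. For $t\leq1$ it is a form $\beta_0$ on $\Cusp^\gen$ which is dual to $\pm s_N$. For $t\geq3$ we may arrange that it is $\pm\mu\,\omega_D$, respectively $\pm\mu'\omega_D$, on the standard tubes and zero elsewhere. Here $\omega_D$ is a fixed compactly supported form of integral one on $D$.

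The pullback of $\beta$ extends over the handles, by the same multiples of $\omega_D$, to a closed form $\hat\beta$ on $P_N$ with compact support. By Lemma \ref{lem:rescale} and \ref{G:conf}, the base $\X_N\times\R$ with the conformal factor $e^{2u}$ has bounded geometry along the support of $\beta$. So Example \ref{ex:integration} provides an $r$-cocycle $I(\beta)$. Near $t=4$ it is pulled back from $D$, because $u$ is constant on the tubes. Its pullback therefore also extends over the handles. We obtain an $r$-cocycle $x_N$ on $P_N$ which represents the class of $\hat\beta$. Let $\Sigma_N$ be a small compact neighbourhood of the support of $\hat\beta$ which carries it.

\subsection{Characteristic numbers}
\begin{lemma}\label{lem:numbers}
One has $p_1^2(x_N)=\pm6$ and $p_2(x_N)=0$.
\end{lemma}
\begin{proof}
On the cap, $TP_N$ is the sum of the tangent bundle along the planes and its orthogonal complement. The complement is pulled back from $\Cusp^\gen$, and we give it a pulled back connection. On the first summand we choose a metric connection for which the radial and angular unit fields are parallel for $t\geq1/2$. For $t\geq1/2$ the sum of the two connections descends along the translations of the fibres. Extend it with this property over $(\T/A)\times(1,4)$. On the handles take the connections of Proposition \ref{prop:fill}(iv), and interpolate in their collars. There both connections descend along the central circle.

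Near each point outside $\{t\leq1/2\}$ there is now a non-zero vector field whose contraction annihilates both the characteristic forms and $\hat\beta$. So their product vanishes in top degree, and only the cap contributes.

On the cap, the total Pontryagin form is $p'\wedge(1+\Phi^2)$, where $p'$ is pulled back from $\Cusp^\gen$ and $\Phi$ is the Euler form of the first summand. Since $\beta_0$ has degree $36$ on a manifold of dimension $39$, we have $p'\wedge\beta_0=\beta_0$. Hence $p_2(x_N)=0$. The form $\Phi$ vanishes for $t\geq1/2$, and by the Gauss--Bonnet theorem it has integral one on each plane. So it is a Thom form. The zero section of the cap is $(\T/T_1)/A$, and its normal Euler class pulls back to $e$ under a covering of degree $N^3$. Therefore
\[p_1^2(x_N)=\int\Phi^4\wedge\beta_0=\pm N^{-3}\langle\kappa,s_N\rangle=\pm6\]
by Lemma \ref{lem:chain}(i).
\end{proof}

We change the sign of $x_N$ if necessary. The outcome of this section is the following.

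\begin{theorem}\label{thm:small}
There are constants $\nu,r,\rho,C>0$ such that, for every large prime $N$, there are an oriented Riemannian $44$-manifold $P_N$ and an $r$-cocycle $x_N$ of degree $36$, carried by a compact set $\Sigma_N$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item A covering of degree at most $N^C$ gives $P_N$ bounded covering geometry along $\Sigma_N$.
\item $\vol(\Sigma_N^\rho)\leq N^{-\nu}$.
\item $p_1^2(x_N)=6$ and $p_2(x_N)=0$. In particular $L(x_N)=-2/15$.
\end{enumerate}
\end{theorem}
\begin{proof}
The support of $\hat\beta$ keeps a uniform distance from the open ends of the pieces. Over a ball in $\X_N$ which is smaller than the injectivity radius, the covering of the first two pieces is a union of copies of the corresponding part over $\widetilde\X$. So (i) follows from Lemma \ref{lem:rescale}, Proposition \ref{prop:fill}(iii) and \ref{G:conf}. Assertion (iii) is Lemma \ref{lem:numbers} together with $L_2=(7p_2-p_1^2)/45$.

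Near $\Sigma_N$ the fibres of $\T/A$ have volume at most $C\eps^{-4}N^{-3}$ before the conformal change. The part of $\Sigma_N^\rho$ where $u=0$ lies over $\{\lambda_2\leq C\eps\}$. By \eqref{eq:siegel} its volume is at most
\[CN^3\eps^8\cdot\eps^{-4}N^{-3}=C\eps^4.\]
Elsewhere the conformal change multiplies volumes by at most $e^{44u_0}\leq\eps^{-C}$. By Lemma \ref{lem:rescale} the part over $\{u>0\}$ contributes at most $\eps^{-C}N^2\cdot N^{-3}$. By Proposition \ref{prop:fill}(ii) the handles contribute at most $\eps^{-C}N^{-1}\log N$. In total
\[\vol(\Sigma_N^\rho)\leq C\eps^4+\eps^{-C}N^{-1}\log N,\]
where no constant depends on $\eps$ or $N$. We take $\eps=N^{-\nu}$ with $\nu>0$ small.
\end{proof}

\section{Homologies between small cycles}\label{sec:homologies}
The cycles of Theorem \ref{thm:small} have the same Pontryagin numbers. We will place them in one manifold in which they are homologous. Polynomial estimates suffice for this, but the coverings have to extend.

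A smooth map has \emph{polynomial bounds} if its derivatives of order $l\geq1$ are at most $C_lN^{Cl}$. Such bounds are preserved by composition. They are also preserved by the inverse function theorem, on balls of radius $N^{-C}$, if the inverse of the differential is at most $N^C$.

\subsection{Simplicial models}
\begin{lemma}\label{lem:nerve}
Let $\Omega=\Sigma_N^{\rho/2}$. There are a connected simplicial complex $K$ of bounded dimension with at most $N^C$ simplices, a map $\varphi\colon\Omega\to K$ and a map $\epsilon\colon\Omega\to\R^n$, with $n\geq60$ independent of $N$, such that the following holds.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The covering of $\Omega$ is the pullback of a finite covering of $K$.
\item The map $\epsilon$ and the barycentric coordinates of $\varphi$ have polynomial bounds, and $|\epsilon(y)-\epsilon(y')|\geq N^{-C}\min(1,d(y,y'))$.
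\end{enumerate}
Moreover $P_N$ has bounded geometry at scale $N^{-C}$ along $\Omega$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:small}(i), balls of a small fixed radius centred in $\Omega$ have volume at least $N^{-C}$. The injectivity radius estimate of \cite[Section 4]{CGT} gives the last assertion.

Apply \ref{G:net} at a scale $s=N^{-C}$ well below the injectivity radius. The balls $B(y_a,3s)$ are convex, and we number them by the integers from $1$ to at most $N^C$. Let $K$ be their nerve, made connected by additional edges, and let $\varphi=(\varphi_a)$. The covering has constant transition functions on the intersections of the balls, which gives (i).

For each colour, form the sum of $\chi_a\cdot(1,a,\exp_{y_a}^{-1})$ over the balls of that colour. Let $\epsilon$ have these sums as its components, padded by zeros. Suppose that $y\in B(y_a,s)$ and $|\epsilon(y)-\epsilon(y')|=\eta\leq N^{-C}$. The first two coordinates for the colour of $a$ show that $|\chi_a(y')-1|\leq\eta$. The remaining ones then give $d(y,y')\leq C\eta$.
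\end{proof}

\begin{lemma}\label{lem:mitosis}
Let $K$ be as above, with a principal bundle for a finite group $G$. Then $K$ is a subcomplex of a connected complex $B$ of bounded dimension with at most $N^C$ simplices, such that $H_i(K;\R)\to H_i(B;\R)$ vanishes for $1\leq i\leq8$. Moreover, a union of copies of the $G$-bundle extends to a finite covering of $B$.
\end{lemma}
\begin{proof}
For $I\subset\{1,\dots,9\}$ let $\Delta_I\colon K\to K^9$ be the identity in the coordinates from $I$ and a fixed vertex in the others. Form $B$ from $K\sqcup K^9$ by attaching, for each non-empty $I$, a cylinder $K\times[0,1]$ along the identity at one end and along $\Delta_I$ at the other. The usual triangulation of products gives the bound on the number of simplices.

By the K\"unneth formula, $H^i(K^9;\R)$ is spanned for $i\leq8$ by products in which some factor has degree zero. The pullback of such a product by $\Delta_I$ does not depend on whether the index of this factor belongs to $I$. Hence $\sum_I(-1)^{|I|}(\Delta_I)_*=0$ on $H_i(K;\R)$. In $B$, every $\Delta_I$ with $I\neq\emptyset$ is homotopic to the inclusion of $K$. So in these degrees the inclusion induces the same map as the constant map $\Delta_\emptyset$.

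Take the product $G^9$-bundle on $K^9$. For $I\neq\emptyset$ its pullback by $\Delta_I$ is associated with a free action of $G$ on the set $G^9$. It is therefore a union of $|G|^8$ copies of the given bundle. Taking the same union on $K$, we can extend over all cylinders.
\end{proof}

\subsection{A common ambient manifold}
For all integers $i\geq i_0$ choose a prime $N_i$ between $2^i$ and $2^{i+1}$, where $i_0$ is large.

\begin{prop}\label{prop:ambient}
There are an oriented Riemannian manifold $Q$, a locally finite family of compact connected subsets $\Lambda_i$, and compact sets $\Xi_i$ with $\Xi_i\cup\Xi_{i+1}\subset\Lambda_i$, such that the following holds.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item A principal bundle for a direct sum of finite groups gives $Q$ bounded covering geometry along $\bigcup_i\Lambda_i$.
\item $\vol(\Xi_i^\rho)\leq C2^{-\nu i}$ and $\vol(\Lambda_i^\rho)\leq2^{Ci}$.
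\item There are $r$-cocycles $x_i$ carried by $\Xi_i$ and $r$-cochains $h_i$ carried by $\Lambda_i$, with $\delta h_i=x_i-x_{i+1}$ and $L(x_i)\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: The target.} Apply Lemma \ref{lem:nerve} to $N_i$. Replace the covering of $K_i$ by the principal bundle of its monodromy group, and apply Lemma \ref{lem:mitosis}. We get complexes $B_i$ of dimension at most $d$, with finite coverings whose monodromy groups we call $G_i$.

Number the vertices of $B_i$ by $v=0,\dots,V-1$. Embed $B_i$ linearly in $\R\times\R^{2d+1}$ by sending $v$ to
\[\big(i,\ v/V,\ (v/V)^2,\ \dots,\ (v/V)^{2d+1}\big).\]
Let $B_\infty$ be the union of all $B_i$ and the first coordinate axis, which meets $B_i$ in its vertex $0$. The group $\pi_1(B_\infty)$ is the free product of the groups $\pi_1(B_i)$. So $B_\infty$ carries a principal bundle for $G=\bigoplus_iG_i$.

By the Vandermonde determinant, the vertices of any two simplices of $B_i$ are affinely independent, and by Cramer's rule the barycentric coordinates are $N_i^C$-Lipschitz for the Euclidean distance. Subdivide the axis at the integers. For each vertex of $B_\infty$ with first coordinate $i$, take the $N_i^{-C}$-neighbourhood of the set where its barycentric coordinate is at least $1/(d+1)$. If $C$ is large, such neighbourhoods have a common point only if the vertices span a simplex. Hence the $G$-bundle extends to their union $O$, an open set which contains the $N_i^{-C}$-neighbourhood of $B_i\cup[i,i+1]$. We disregard the part of the axis before $i_0$.

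Let $\Gr$ be the Grassmannian of oriented $44$-planes in $\R^n$, with tautological bundle $\gamma$. Let $\mathcal G$ be the total space of the sum of $\gamma$ and a normal bundle of $\Gr$ in a Euclidean space. Then $T\mathcal G|_{\Gr}$ is the sum of $\gamma$ and a trivial bundle. Fix a metric on $\mathcal G$ and put
\[Z=\mathcal G\times O\times\R^n.\]

\emph{Step 2: The embeddings.} The Gauss map of $\epsilon$, together with $\varphi$ and $\epsilon$, defines an embedding $\Psi_i\colon\Sigma_{N_i}^{\rho/2}\to Z$. A complement of its tangent bundle is the sum of $T\mathcal G$, $TO$ and the normal bundle of $\epsilon$. This complement is trivialized, because $\gamma$ and the normal bundle of $\epsilon$ add up to $\R^n$. All these data have polynomial bounds. By Lemma \ref{lem:nerve}(ii) and the inverse function theorem, the exponential map embeds the discs of radius $N_i^{-C}$ in the complement over $\Omega_i=\Sigma_{N_i}^{\rho/4}$. After rescaling the discs we have open embeddings
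\[\Omega_i\times D'\to Z,\]
where $D'$ is a unit disc of fixed dimension. They have disjoint images, and they and their inverses have polynomial bounds. We choose them to preserve the orientation. Use them to glue
\[Q=Z\times(0,\infty)\ \cup\ \bigcup_i\Omega_i\times D'\times(-\infty,0].\]
The $G$-bundle extends over the cylinders. Each of its components over $\Omega_i$ covers a component of the covering from Theorem \ref{thm:small}.

On the $i$-th cylinder use the product metric from $Z$ for $t\geq-1$ and the product metric from $P_{N_i}\times D'$ for $t\leq-2$, and interpolate in between. Let $\Omega'_i$ be the closure of $\Sigma_{N_i}^{\rho/8}$. Let $\Lambda'_i$ be the union of the sets
\[\Omega'_l\times\tfrac12\overline{D'}\times[-4,1]\qquad(l=i,i+1)\]
and of
\[\Gr\times(B_i\cup[i,i+1]\cup B_{i+1})\times\mathbb B_i\times\{1\}.\]
Here $\mathbb B_i\subset\R^n$ is a closed ball of radius $2^{Ci}$ which contains the images of both maps $\epsilon$. The set $\Lambda'_i$ is compact and connected, and $Q$ has bounded geometry at scale $2^{-Ci}$ along it.

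Now multiply the metric by $e^{2w}$ for the following controlled function $w\geq0$, in which $C_1$ is a large constant. On $Z\times(0,\infty)$ it is a monotone function of the first coordinate of $O$, and it equals $C_1i$ where this coordinate is within $1/3$ of $i$. On the $i$-th cylinder it is a monotone function of $t$, equal to $C_1i$ for $t\geq-5$ and to $0$ for $t\leq-C_1i-6$. Put $t_i=-C_1i-8$ and
\begin{align*}
\Xi_i&=\Omega'_i\times\tfrac12\overline{D'}\times[t_i-1,t_i+1],\\
\Lambda_i&=\Lambda'_i\cup\bigcup_{l=i,i+1}\Omega'_l\times\tfrac12\overline{D'}\times[t_l-1,-4].
\end{align*}
By \ref{G:conf}, $Q$ itself has bounded geometry along $\Lambda'_i$, and its covering has bounded geometry along all of $\Lambda_i$. This gives (i). Assertion (ii) follows from Theorem \ref{thm:small}(ii), since $w=0$ near $\Xi_i$ and $w\leq Ci$ near $\Lambda_i$.

\emph{Step 3: The cochains.} Let $o$ be an $r$-cocycle near the centre of $D'$ which is dual to a point. On the $i$-th cylinder put
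\[x_i(t)=x_{N_i}\times o\times\delta1_{(t,\infty)}\quad(t\leq-3),\qquad x_i=x_i(t_i).\]
Then $L(x_i)=\pm2/15$, and
\begin{equation}\label{eq:slide}
x_i-x_i(-3)=\pm\delta\big(x_{N_i}\times o\times1_{(t_i,-3]}\big).
\end{equation}
Let $z_i$ be an $8$-cycle in $\Omega_i'$ which is dual to $x_{N_i}$. Up to a sign independent of $i$, the cocycle $x_i(-3)$ is dual to $z_i\times\{0\}\times\{-3\}$. This cycle is homologous in $\Lambda'_i$ to $\Psi_i(z_i)\times\{1\}$. The second component of $\Psi_i$ factors through $K_i$. By Lemma \ref{lem:mitosis} and the K\"unneth formula, $\Psi_i(z_i)$ is therefore homologous to the product of the Gauss image of $z_i$ with a point. The same applies to $z_{i+1}$.

The group $H^8(\Gr;\R)$ is spanned by $p_1^2$ and $p_2$. So the two Gauss images are homologous by Theorem \ref{thm:small}(iii). Thus the class of $x_i(-3)-x_{i+1}(-3)$ vanishes in the compactly supported cohomology of a small neighbourhood of $\Lambda'_i$. By Lemma \ref{lem:thick} this cocycle is a coboundary at a uniform scale. Together with \eqref{eq:slide} this gives $h_i$, after a slight enlargement of $\Lambda_i$.
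\end{proof}

\section{Examples with irrational signature}\label{sec:examples}

\subsection{Cartesian powers}
The homologies of Proposition \ref{prop:ambient} are large. In a power of $Q$ we can move one factor at a time, and the remaining factors compensate for this.

\begin{theorem}\label{thm:main}
There is an integer $k_0$ such that, for every $k\geq k_0$ and every $\alpha\in\R$, there is a connected, complete, oriented Riemannian manifold $M^{4k}$ with $|\sec_M|\leq1$, finite volume and $\sigma(M)=\alpha$. It has a regular covering of injectivity radius at least $1$ whose deck group is a subgroup of a direct sum of finite groups.
\end{theorem}
\begin{proof}
Keep the notation of Proposition \ref{prop:ambient}, and let $j$ be the degree of the cocycles $x_i$. Choose $m$ so that $\nu(m-1)$ exceeds the constant in the exponent of the bound for $\vol(\Lambda_i^\rho)$. On $Q^m$ consider the locally finite sum
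\[h=\sum_{i\geq i_0}\ \sum_{l=0}^{m-1}(-1)^{jl}\,x_{i+1}^{\times l}\times h_i\times x_i^{\times(m-1-l)}.\]
The coboundary of the inner sum telescopes to $x_i^{\times m}-x_{i+1}^{\times m}$. Hence $\delta h=x_{i_0}^{\times m}$. This cocycle has a compact carrier, and $L(\delta h)=\pm(2/15)^m\neq0$ because the $L$-class is multiplicative.

The cochain $h$ is carried by a small neighbourhood of the closed set $\Theta=\bigcup_i\Theta_i$, where
\[\Theta_i=\bigcup_{l=0}^{m-1}(\Xi_i\cup\Xi_{i+1})^l\times\Lambda_i\times(\Xi_i\cup\Xi_{i+1})^{m-1-l}.\]
Since $\Lambda_i$ is connected, moving one coordinate at a time shows that $\Theta_i$ is connected. It meets $\Theta_{i+1}$ in $\Xi_{i+1}^m$, so $\Theta$ is connected as well. The product bundle gives $Q^m$ bounded covering geometry along $\Theta$, and its group is again a direct sum of finite groups. By the choice of $m$,
\[\vol(\Theta^\rho)\leq\sum_{i\geq i_0}m\,2^{Ci}\big(2C\,2^{-\nu i}\big)^{m-1}<\infty.\]
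Theorem \ref{thm:round} now produces $M$ whenever $4k\geq m\dim Q+4$. We take a component of its principal bundle as the covering. Finally we multiply the metric by a large constant, which achieves the stated bounds and does not change $\sigma(M)$.
\end{proof}

\subsection{Towards dimension eight?}
We have not computed $k_0$, and the value given by the proof is very large. The loss comes from the crude estimates of Section \ref{sec:homologies} and from the last step in the proof of Theorem \ref{thm:round}. The cycles of Theorem \ref{thm:small} already exist in dimension eight, the first dimension not covered by Rong's theorem. We do not know whether they can be joined there by homologies of finite total volume.

Cheeger and Gromov also conjectured rationality for the limit of the $\eta$-invariants of a \emph{fixed} closed manifold whose volume collapses with bounded covering geometry (see \cite[Section 1d]{RongICM}). Theorem \ref{thm:main} does not decide this second question, because our construction gives no control over the diffeomorphism types of the cross-sections of the ends.

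\end{document}
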